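# Gradient regularity of singular orthotropic p-harmonic functions in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the orthotropic $p$-Laplace equation in $\mathbb R^3$ have Hölder continuous gradient for $\frac43\le p<2$. For every $1<p<2$ we prove $C^1$ regularity near each point where the gradient has a nonzero Lebesgue value. The proof rests on non-convex tilt functions of the gradient that satisfy a Schoen-type inequality across the singular planes, and on a De Giorgi iteration that uses no cutoff in the singular direction.

## 1. Introduction

Orthotropic $p$-harmonic functions are the local minimizers of $\int\sum_i|\partial_iu|^p$. Equivalently, they are the weak solutions $u\in W^{1,p}_{\rm loc}(\Omega)$ of
$$\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p-2}\partial_iu\big)=0.\tag{1.1}$$
For $1<p<2$, the ellipticity ratio of (1.1) blows up whenever a single partial derivative vanishes. The $C^{1,\alpha}$ theory of the usual $p$-Laplacian (see [DiB83]) therefore does not apply.

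Solutions are locally Lipschitz in every dimension, by Fonseca–Fusco [FF97] for $p<2$ and Bousquet–Brasco–Leone–Verde [BBLV18] for $p\ge2$. In the plane, Bousquet–Brasco [BB18] proved that they are $C^1$, and Ricciotti [Ric19] found a logarithmic modulus for $p<2$. Hölder estimates for the gradient in the plane appear in the recent preprints [P1, P2]. Continuity of the gradient for $n\ge3$ is listed as an open problem in [BBLV18, Remark 1.3]. We know of no earlier published result that gives it for $n=3$ and any $p<2$.

For general convex integrands, De Silva–Savin [DS10] and Mooney [Moo20] localize the image of the gradient by means of subsolutions. In higher dimensions, Mooney uses non-convex ones to obtain $C^1$ regularity when the degeneracy set is finite and lies in a two-plane. For (1.1) in $\mathbb R^3$ the degeneracy set consists of three full planes.

Our method comes from minimal hypersurfaces. Extending the inequality of Schoen–Simon [SS81], Wang–Zhang [WZ26] construct tilt functions of the unit normal with prescribed zeros. These are subsolutions only because the second fundamental form is trace-free. They then apply Bellettini's De Giorgi iteration [Bel25]. We carry this idea over to (1.1), with a normalized Hessian in place of the second fundamental form.

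### 1.1. Main result

**Theorem 1.1.** *Let $\frac43\le p<2$. There are $\alpha\in(0,1)$ and $C$, depending only on $p$, with the following property. Every weak solution of (1.1) in $\Omega\subset\mathbb R^3$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$, and for $B_R\Subset\Omega$,*
$$\sup_{B_{R/2}}|\nabla u|+R^\alpha[\nabla u]_{C^{0,\alpha}(B_{R/2})}\le C\Big(R^{-3}\int_{B_R}|\nabla u|^p\Big)^{1/p}.$$

In particular, entire solutions with bounded gradient are affine. In the whole singular range we have the following.

**Theorem 1.2.** *Let $1<p<2$. A weak solution of (1.1) in $\Omega\subset\mathbb R^3$ is $C^1$ in a neighborhood of every point at which $\nabla u$ has a nonzero Lebesgue value.*

**Remark 1.3.** We do not settle full regularity for $1<p<\frac43$, and we do not treat $p>2$ or $n\ge4$. The assumption $p\ge\frac43$ enters only in Step 4 of Section 5.1.

Both theorems follow from an estimate for a class of smooth solutions that is closed under anisotropic rescaling. Write $u_i=\partial_iu$ and $\mathcal C=[-1,1]^3$.

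**Definition 1.4.** A smooth function $u$ on a ball of $\mathbb R^3$ is a *normalized solution* if $\nabla u\in\mathcal C$ and $\sum_ia_i(u_i)u_{ii}=0$, where
$$a_i(t)=|\lambda_it+\omega_i|^{p-2},\qquad\lambda_i>0,\quad\omega_i\in\mathbb C\setminus\mathbb R,\quad\lambda_i^2+|\omega_i|^2=1.$$

**Theorem 1.5.** *Let $1<p<2$ and $\delta,\Lambda>0$. There is $\rho=\rho(p,\delta,\Lambda)\in(0,1)$ such that every normalized solution in $B_1$ satisfies $|\nabla u-\nabla u(0)|\le\delta$ in $B_\rho$, provided that*

1. *$p\ge\frac43$ (in which case $\rho$ does not depend on $\Lambda$), or*
2. *$a_1(u_1)\le\Lambda$ in $B_1$.*

### 1.2. Strategy of the proof

If Theorem 1.5 fails, the gradients of a blow-up sequence accumulate on a nontrivial continuum $K$. We touch $K$ with tilt functions.

A Harnack inequality is not available on a singular plane. However, if the contact point lies only on the plane where $a_3=\infty$, we can run De Giorgi's iteration with cutoffs independent of $x_3$. This shows that the contact point must be attained along one of the two $x_3$-half-axes. Each half-axis contains a point where the gradients converge, so there are only finitely many such contact points. It follows that $\operatorname{conv}K$ is a polytope.

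We then remove a vertex. If it lies on at most one singular plane, we use a tilt function with a cusp there. If it lies on two, we use barriers whose level sets resemble catenoids.

### 1.3. Organization of the paper

Section 2 contains an $\varepsilon$-regularity lemma and the construction of $K$. The tilt functions are built in Section 3, and the contact theorem is proved in Section 4. Section 5 proves the main results. Appendix A contains the iteration lemma and the approximation scheme.

## 2. Preliminaries

Throughout, $1<p<2$ and $p'=p/(p-1)>2$. We write ${\rm Sym}_0$ for the symmetric trace-free $3\times3$ matrices.

### 2.1. The coefficients

The parameters $(\lambda,\omega)$ range in the compact set $\{\lambda\ge0,\ \lambda^2+|\omega|^2=1\}$. A limiting coefficient may equal $+\infty$ at one point $z$, and then $a(t)=\lambda^{p-2}|t-z|^{p-2}$. Put $A(t)=\int_0^ta$ and $f(t)=\int_0^tA$.

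For $|t|\le1$ we have $|\lambda t+\omega|\le\sqrt2$. Moreover, either $\lambda\ge\frac14$ or $|\lambda t+\omega|\ge\frac12$ on $[-1,1]$. Hence
$$a\ge\tfrac12\ \text{ on }[-1,1],\qquad\int_Ia\le C(p)|I|^{p-1}\ \text{ for measurable }I\subset[-1,1].\tag{2.1}$$
In particular $|A|\le C(p)$. When the parameters converge, $1/a$, $A$ and $f$ converge uniformly on $[-1,1]$.

### 2.2. ε-regularity

For a normalized solution put $\sigma_i=A_i(u_i)$ and $L=\sum_i\partial_i(a_i(u_i)\partial_i\,\cdot\,)$. Then $\partial_l\sigma_i=a_i\partial_iu_l$ and $Lu_l=0$. Testing with $\phi\eta^2$, where $\phi=(\pm u_l-t)_+$, gives
$$\sum_i\int a_i(\partial_i\phi)^2\eta^2=\mp\sum_i\int\partial_l\sigma_i\ \phi\,\partial_i(\eta^2).\tag{2.2}$$

**Lemma 2.1.** *A normalized solution in $B_1$ satisfies $\int_{B_{1/2}}|D^2u|^2\le C(p)$. Moreover, for each $d>0$ there is $\varepsilon=\varepsilon(p,d)>0$ such that, for $|t_0|\le1$,*
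$$\int_{B_1}(\pm u_l-t_0)_+^2\le\varepsilon\quad\Longrightarrow\quad\pm u_l\le t_0+d\ \text{ in }B_{1/2}.$$

*Proof.* We integrate by parts in $x_l$ on the right of (2.2), a standard device for singular equations (cf. [DiB83, BB18]). For $t\ge-2$ and $0\le\eta\le1$, the bounds $|\sigma_i|\le C$, $\phi\le3$ and $a_i\ge\frac12$ give
$$\int|\nabla\phi|^2\eta^2\le C\int_{\{\phi>0\}}\big(|\nabla\eta|^2+|D^2\eta|\big).$$
The first claim is the case $t=-2$. The second follows from Lemma A.1. ∎

### 2.3. The limit set

**Lemma 2.2.** *Suppose Theorem 1.5 fails. Then there are normalized solutions $u^k$ in balls $B_{R_k}$, $R_k\to\infty$, and a compact connected set $K\subset\mathcal C$ with more than one point, such that:*

- *(a) the parameters of the coefficients $a_i^k$ converge to those of some $a_i$;*
- *(b) $\operatorname{dist}(\nabla u^k,K)\to0$ locally uniformly in $\mathbb R^3$;*
- *(c) every $\xi\in K$ equals $\lim\nabla u^k(x_k)$ for some $x_k\to0$;*
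- *(d) $\nabla u^k\to V$ weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$, with $V\in K$ a.e.*

*In case (2), also $a_1(\xi_1)\le\Lambda$ for all $\xi\in K$.*

*Proof.* Take counterexamples $v^k$ with $\rho=1/k$. Along a subsequence the parameters converge, and for each $j\ge2$ the sets $\nabla v^k(\overline B_{1/j})$ converge in Hausdorff distance to a set $K_j$. The $K_j$ are decreasing continua of diameter at least $\delta$. So $K=\bigcap K_j$ is such a continuum, and $K_j\to K$.

Choose $k(j)\to\infty$ so that the images of both $\overline B_{1/j}$ and $\overline B_{1/j^3}$ under $\nabla v^{k(j)}$ converge to $K$. The functions $u^j(x)=j^2v^{k(j)}(x/j^2)$ satisfy (a)–(c). Lemma 2.1 gives (d) along a further subsequence. The last claim follows from (c) and the uniform convergence of $1/a_1^k$. ∎

We fix this sequence until the end of Section 5.1. The coordinate $i$ is called *singular* at $\xi$ if $a_i(\xi_i)=\infty$, and *regular* otherwise.

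**Lemma 2.3.** *Each of the six open coordinate half-axes contains a point $y$ for which there is $\xi_y\in\mathcal C$ with the following property. For every $d>0$ there is $r>0$ such that $|\nabla u^k-\xi_y|\le d$ in $B_r(y)$ for all large $k$.*

*Proof.* Let $e=\pm e_j$, and let $T_r$ be the $r$-neighborhood of the segment $[e,2e]$. Then
$$\int_1^2\frac1r\int_{B_r(te)}|DV|^2\,dx\,dt\le2\int_{T_r}|DV|^2\to0\qquad\text{as }r\to0.$$
By Fatou's lemma there are $y=te$ and $r_m\to0$ with $r_m^{-1}\int_{B_{r_m}(y)}|DV|^2\to0$. By Poincaré's inequality, along a subsequence $r_m^{-3}\int_{B_{r_m}(y)}|V-\xi_y|^2\to0$ for some $\xi_y\in\mathcal C$. Fix $m$ large, use (d), and apply Lemma 2.1 in $B_{r_m}(y)$. ∎

Fix one such point on each half-axis, and let $E$ be the set of the corresponding values $\xi_y$. Thus $E$ has at most six elements.

## 3. A Schoen-type differential inequality

### 3.1. Construction of the tilt functions

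Let $\Psi(\xi)=\operatorname{diag}(a_i(\xi_i))$. For a function $G$ of the gradient, set
$$\gamma_G=\Psi^{-1/2}DG,\qquad Q_G=\Psi^{-1/2}D^2G\,\Psi^{-1/2}.$$
The next identity is the counterpart of [WZ26, Lemma 3.1].

**Lemma 3.1.** *Let $u$ be a normalized solution, and let $\Psi$ and $Q_G$ be formed with its coefficients. Then $S=\Psi^{1/2}D^2u\,\Psi^{1/2}$ belongs to ${\rm Sym}_0$, and*
$$L\big(G(\nabla u)\big)=\operatorname{tr}(SQ_GS).$$

*Proof.* We have $\operatorname{tr}S=\sum a_iu_{ii}=0$. Since $Lu_l=0$, both sides of the identity equal $\sum_{i,l,m}a_iG_{lm}u_{il}u_{im}$. ∎

For the limiting coefficients we only use functions of the form
$$G(\xi)=\Theta\big(\xi,f_1(\xi_1),f_2(\xi_2),f_3(\xi_3)\big),\qquad\Theta\in C^2.\tag{3.1}$$
Off the singular planes, $D^2G=\operatorname{diag}(\Theta_{f_i}a_i)+R$, where $R$ is a polynomial in $D^2\Theta$ and the $A_i$. Therefore $\gamma_G$ and $Q_G$ extend continuously across these planes.

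Let $G^k$ be defined by (3.1) with $f_i^k$ in place of $f_i$, and let $Q^k$ be its normalized Hessian with respect to the $a_i^k$. By Section 2.1,
$$G^k\to G\quad\text{and}\quad Q^k\to Q_G\quad\text{locally uniformly}.\tag{3.2}$$
We will also use the chain rule $Q_{\chi(G)}=\chi'(G)Q_G+\chi''(G)\,\gamma_G\otimes\gamma_G$.

**Definition 3.2.** A function $G$ of the form (3.1) is a *tilt function at* $\xi_0$ if
$$\operatorname{tr}\big(SQ_G(\xi_0)S\big)>0\qquad\text{for all }S\in{\rm Sym}_0\setminus\{0\}.$$
A point $\xi_0\in K$ is a *contact point* if, for some tilt function $G$ at $\xi_0$, the restriction $G|_K$ has a local maximum at $\xi_0$.

The following criterion uses the trace-free algebra of [WZ26, Section 3.2].

**Lemma 3.3.** *Suppose that at $\xi_0$ we have $\gamma=\gamma_G\ne0$, and that the trace of $Q_G$ on the plane $\gamma^\perp$ is positive. Then $e^{\beta G}$ is a tilt function at $\xi_0$ for large $\beta$.*

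*Proof.* We must show that $\operatorname{tr}(SQ_GS)+\beta|S\gamma|^2>0$ on the unit sphere of ${\rm Sym}_0$. If $S\gamma=0$, then $S$ is a trace-free map of the plane $\gamma^\perp$, so $S^2$ is $\frac12$ times the projection onto that plane. For such $S$ the first term is positive. The claim follows by compactness. ∎

Given $q\in\mathcal C$, put
$$b_i(\xi)=f_i(\xi_i)-f_i(q_i)-A_i(q_i)(\xi_i-q_i).$$
By (2.1), $b_i\ge\frac14(\xi_i-q_i)^2$. Also $Q_{b_i}=e_i\otimes e_i$, and $\gamma_{b_i}$ is parallel to $e_i$. Direct computation in the singular case, and Taylor's formula in the regular case, give
$$|\gamma_{b_i}|^2=p'b_i\ \text{ if $i$ is singular at $q$},\qquad|\gamma_{b_i}|^2=(2+o(1))\,b_i\ \text{ as }\xi\to q\text{ otherwise}.\tag{3.3}$$

### 3.2. Near a point with at most one singular coordinate

**Proposition 3.4.** *Suppose the coordinates $1$ and $2$ are regular at $q$. Put*
$$M=6p',\qquad\epsilon=\frac1{12M},\qquad P=M(b_1+b_2)+b_3.$$
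*Then $P^{\frac12-\epsilon}$ is a tilt function at every $\xi\in\mathcal C\setminus\{q\}$ sufficiently close to $q$.*

*Proof.* Up to a positive factor, the normalized Hessian of $P^{\frac12-\epsilon}$ is
$$\widetilde Q=\operatorname{diag}(M,M,1)-(1+2\epsilon)\,g\otimes g,\qquad g=\frac{\gamma_P}{\sqrt{2P}}.$$
Rotate the first two axes so that $g=g_1e_1+g_3e_3$. This does not change $\operatorname{diag}(M,M,1)$. With $s=b_3/P\in[0,1]$, (3.3) and $p'>2$ give, near $q$,
$$g_1^2\le\big(1+\tfrac\epsilon2\big)M(1-s),\qquad g_3^2\le\tfrac12p's.$$

Let $S\in{\rm Sym}_0$ and $n_i=|Se_i|$. Since $\operatorname{tr}S=0$,
$$n_1^2\le2(n_2^2+n_3^2),\qquad n_3^2\le2(n_1^2+n_2^2),$$
$$|Se_1\cdot Se_3|=|S_{12}S_{23}-S_{22}S_{13}|\le n_2n_3.$$
Therefore
$$\begin{aligned}|Sg|^2&\le g_1^2n_1^2+g_3^2n_3^2+2|g_1g_3|n_2n_3\\&\le g_1^2\big(n_1^2+\tfrac12n_2^2\big)+3g_3^2n_3^2\\&\le\big(g_1^2+Ms\big)\big(n_1^2+\tfrac12n_2^2\big)\le\big(1+\tfrac\epsilon2\big)M\big(n_1^2+\tfrac12n_2^2\big).\end{aligned}$$
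As $(1+2\epsilon)(1+\frac\epsilon2)M\le M+\frac14$, we conclude that
$$\operatorname{tr}(S\widetilde QS)\ge\Big(\frac M2-\frac18\Big)n_2^2+n_3^2-\frac14n_1^2\ge\frac12(n_2^2+n_3^2)\ge\frac16|S|^2.\qquad∎$$

### 3.3. Near a point with two singular coordinates

**Proposition 3.5.** *Suppose the coordinates $2$ and $3$ are singular at $q$. Put*
$$H=b_2+b_3,\qquad\nu=\frac{2-p}p,\qquad G=H^\nu-Y(q_1-\xi_1),$$
*where $Y\in C^2$. Assume that at $\xi_0\in\mathcal C$ we have $H>0$ and $Y''<\frac\nu2H^{\nu-1}$. Then $e^{\beta G}$ is a tilt function at $\xi_0$ for large $\beta$.*

*Proof.* Put $\kappa=\nu H^{\nu-1}$. By (3.3), $|\gamma_H|^2=p'H>0$. Let $\hat\gamma=\gamma_H/|\gamma_H|$, and let $\tau$ be a unit vector orthogonal to $e_1$ and $\hat\gamma$. Since $(1-\nu)p'=2$, in the basis $(e_1,\hat\gamma,\tau)$ we have
$$Q_G=\operatorname{diag}\big(-Y''/a_1,\ -\kappa,\ \kappa\big).$$
The vector $\gamma_G$ lies in the span of $e_1$ and $\hat\gamma$, and its $\hat\gamma$-component is nonzero. Thus $\gamma_G^\perp$ is spanned by $\tau$ and a vector $\cos\vartheta\,e_1+\sin\vartheta\,\hat\gamma$ with $\cos\vartheta\ne0$. The trace of $Q_G$ on this plane is
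$$\cos^2\vartheta\,\big(\kappa-Y''/a_1\big),$$
which is positive because $a_1\ge\frac12$. Now apply Lemma 3.3. ∎

## 4. The contact theorem

**Theorem 4.1.** *Every contact point with at most one singular coordinate belongs to $E$.*

*Proof.* Let $\xi_0$ be such a point, with tilt function $G$. We may assume that the coordinates $1$ and $2$ are regular at $\xi_0$. After subtracting $G(\xi_0)+|\xi-\xi_0|^4$, which does not change $Q_G(\xi_0)$, the local maximum is strict and equal to $0$.

Suppose $\xi_0\notin E$. By (3.2) there are an open ball $U$ centered at $\xi_0$ and a constant $\Lambda_0$ such that:

- $\overline U\cap E=\emptyset$, and $G<0$ on $K\cap\overline U\setminus\{\xi_0\}$;
- for large $k$, on $\overline U\cap\mathcal C$ we have $a_1^k,a_2^k\le\Lambda_0$ and $\operatorname{tr}(SQ^kS)\ge0$ for all $S\in{\rm Sym}_0$.

Let $s_-e_3$ and $s_+e_3$, with $s_-<0<s_+$, be the chosen points on the $x_3$-axis. By Lemma 2.3 there is $r_0>0$ such that, for large $k$, $\nabla u^k\notin\overline U$ near both flat ends of the cylinder $Z_1$, where
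$$Z_r=\{x_1^2+x_2^2<r^2r_0^2,\ \ s_-<x_3<s_+\}.$$

By Lemma 2.2(b) and (3.2), there are $h>0$ and positive numbers $\varepsilon_k\to0$ such that, on $\overline Z_1$ and for large $k$,
$$G^k(\nabla u^k)\le\varepsilon_k\ \text{ where }\nabla u^k\in\overline U,\qquad G^k(\nabla u^k)\le-2h\ \text{ where }\nabla u^k\in\partial U.$$
Define
$$\psi_k=\Big(\log\frac h{2\varepsilon_k-G^k(\nabla u^k)}\Big)_+\ \text{ where }\nabla u^k\in U,\qquad\psi_k=0\ \text{ elsewhere}.$$
This function is Lipschitz on $\overline Z_1$ and vanishes near the flat ends. By Lemma 3.1,
$$L\psi_k\ge\sum_ia_i^k(\partial_i\psi_k)^2\qquad\text{on }\{\psi_k>0\}.$$

Let $t\ge0$, and let $\eta=\eta(x_1,x_2)$ be a cutoff supported in $\{x_1^2+x_2^2<r_0^2\}$. Multiply by $\eta^2\min\{1,(\psi_k-t)_+/\theta\}$ and integrate by parts over $Z_1$. There are no boundary terms, and the term containing the derivative of the minimum has a favorable sign. Letting $\theta\to0$ and using Cauchy–Schwarz, we get
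$$\int_{\{\psi_k>t\}}\sum_{i=1}^3a_i^k(\partial_i\psi_k)^2\eta^2\le4\int_{\{\psi_k>t\}}\sum_{i=1}^2a_i^k(\partial_i\eta)^2.$$
The possibly large coefficient $a_3^k$ occurs only on the left. Hence
$$\int_{Z_1}|\nabla(\psi_k-t)_+|^2\eta^2\le8\Lambda_0\int_{Z_1\cap\{\psi_k>t\}}|\nabla\eta|^2.\tag{4.1}$$

Take $t=0$ and apply Poincaré's inequality along the $x_3$-direction. This bounds $\int_{Z_{3/4}}\psi_k^2$ independently of $k$. By (4.1) and Lemma A.1 with $d$ large, $\psi_k$ is bounded on $Z_{3/8}$ independently of $k$.

On the other hand, Lemma 2.2(c) gives $x_k\to0$ with $\nabla u^k(x_k)\to\xi_0$. Then $\psi_k(x_k)\to\infty$, a contradiction. ∎

## 5. Regularity

### 5.1. Proof of Theorem 1.5

Suppose the theorem fails, and let $K$ be as in Lemma 2.2.

*Step 1. The set $\operatorname{conv}K$ is a polytope.*

For $e\in\mathbb R^3$ and $R>0$, the function $G=\sum_if_i(\xi_i)+R\,e\cdot\xi$ is strictly convex and has $Q_G=I$. Its maximum over $\operatorname{conv}K$ is attained at an extreme point. That point belongs to $K$ and is a contact point.

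By Theorem 4.1, it lies in $E$ or has at least two singular coordinates. Points of the second kind lie on at most three lines, and each line contains at most two extreme points. So all these maximum points belong to one finite set $E'\subset K$. Letting $R\to\infty$ gives $\max_Ke\cdot\xi=\max_{E'}e\cdot\xi$ for every $e$. Hence $\operatorname{conv}K=\operatorname{conv}E'$.

*Step 2. Every vertex has at least two singular coordinates.*

Otherwise, after relabeling, the coordinates $1$ and $2$ are regular at some vertex $q$. Since $q$ is a vertex of a polytope, there is $e$ with $e\cdot(\xi-q)\ge|\xi-q|$ on $K$.

Choose $r$ so small that, on $\mathcal C\cap\overline B_r(q)\setminus\{q\}$, Proposition 3.4 applies, the coordinates $1$ and $2$ are regular, and there is no point of $E$. For $N$ large, the function
$$G=P^{\frac12-\epsilon}-N\,e\cdot(\xi-q)$$
is negative on $K\cap\partial B_r(q)$. Since $P\ge\frac14|\xi-q|^2$, it is positive at all $\xi\in K\setminus\{q\}$ close to $q$. Such points exist because $K$ is a nontrivial continuum.

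Thus $G$ has a positive maximum over $K\cap\overline B_r(q)$, attained at some $\xi_0\in B_r(q)\setminus\{q\}$. The linear term does not affect $Q_G$, so $\xi_0$ is a contact point. This contradicts Theorem 4.1.

*Step 3. Choice of a vertex.*

There are at least two vertices, and at most one point has three singular coordinates. So some vertex has exactly two, which we may take to be $2$ and $3$. In case (2) this is automatic. Let $\ell$ be the line on which both are singular.

Any vertex off $\ell$ has singular first coordinate, so all such vertices share the same value $\xi_1=z_1$. After reflecting $x_1$ if necessary, we can therefore choose a vertex $q\in\ell$ such that its first coordinate is regular and
$$w:=q_1-\xi_1>0\quad\text{on }K\setminus\{q\}.$$
The sets $K_r=K\cap\{w\le r\}$ shrink to $\{q\}$ as $r\to0$.

*Step 4. We have $K_r\subset\ell$ for small $r$.*

In case (2), every vertex lies on $\ell$, so $K\subset\ell$. Assume therefore that $p\ge\frac43$, that is, $\nu\le\frac12$ in Proposition 3.5.

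Fix $r$ so small that on $K_r$ the first coordinate is regular, $H\le1$, and no point other than $q$ belongs to $E$. Put $m=H^\nu\le1$. Since $\nu\le\frac12$, we have $H^{\nu-1}\ge1/m$ where $m>0$.

We claim the following comparison principle. *Let $Y\in C^2([0,r])$ satisfy $Y\ge0$ and $Y(r)\ge1$. If $Y''(w)<\nu/(2m)$ at every point of $K_r$ where $m>0$, then $m\le Y(w)$ on $K_r$.*

If not, $m-Y(w)$ has a positive maximum over $K_r$ at a point $\xi_0$ with $m>0$ and $0<w<r$. By Proposition 3.5, $\xi_0$ is a contact point. It has at most one singular coordinate because $H(\xi_0)>0$, and it is not in $E$. This contradicts Theorem 4.1 and proves the claim.

Taking $Y=w/r$ gives $m\le w/r$. Next, since $\int_0^r(r-w)\,w^{-1}dw=\infty$, there is a function $Y\in C^2([0,r])$ that vanishes near $0$ and satisfies
$$0\le Y''\le\frac{\nu r}{4w},\qquad Y(r)\ge1.$$
Because $m\le w/r$, the comparison principle applies to this $Y$. Hence $H=0$ on $K$ near $q$, which proves Step 4.

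*Step 5. Conclusion.*

Fix $t_0\in(-1,q_1)$ such that $K\cap\{\xi_1\ge t_0\}\subset\ell$ and $a_1$ is finite on $[t_0,q_1]$. Put $\phi_k=(u_1^k-t_0)_+$, and let $\eta\in C_c^\infty(\mathbb R^3)$.

By Lemma 2.2(b), on $\{\phi_k>0\}\cap\operatorname{spt}\eta$ we have $a_1^k\le C$ for large $k$, with $C$ independent of $\eta$. On the same set, $\sigma_j^k-A_j(q_j)\to0$ uniformly for $j=2,3$. We use (2.2) with $l=1$ and integrate by parts in the terms $j=2,3$:
$$\sum_i\int a_i^k(\partial_i\phi_k)^2\eta^2=-2\int a_1^k\,\partial_1\phi_k\,\phi_k\,\eta\,\partial_1\eta+\sum_{j=2,3}\int\big(\sigma_j^k-A_j(q_j)\big)\,\partial_1\big(\phi_k\,\partial_j(\eta^2)\big).$$
The last sum tends to $0$, because $\phi_k$ is bounded in $W^{1,2}_{\rm loc}$. Thus $\phi=(V_1-t_0)_+$ satisfies
$$\int|\nabla\phi|^2\eta^2\le C\int\phi^2(\partial_1\eta)^2.$$
For $\eta=\eta_0(x_1/R)\,\eta_1(x_2,x_3)$ the right side is $O(1/R)$. Letting $R\to\infty$ shows that $\phi$ is constant.

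If $\phi=0$, Lemma 2.1 gives $\limsup_k\sup_{B_{1/2}}u_1^k\le t_0<q_1$. This contradicts Lemma 2.2(c).

If $\phi>0$, then $V\in\ell$ a.e. and $V_1$ is constant, so $V$ is constant. By Lemma 2.1, $\nabla u^k\to V$ uniformly in $B_{1/2}$. Then $K$ is a single point, again a contradiction. ∎

### 5.2. Proof of Theorem 1.1

We upgrade Theorem 1.5 by intrinsic rescaling. For $0<r<1$, let $\Omega_*(r)$ be the supremum of $|u_i(x)-u_i(0)|$ over all normalized solutions in $B_1$, all $i$ and all $|x|\le r$. Let $\rho$ be given by Theorem 1.5 with $\delta=\frac1{32}$.

Fix a normalized solution $u$, and put $c=\nabla u(0)$ and
$$N_i(s)=\big(\lambda_i^2s^2+|\omega_i+\lambda_ic_i|^2\big)^{1/2}.$$
By Section 2.1, $s/4\le N_i(s)\le2$ for $0<s\le1$. Hence
$$\tfrac12s^2\le s^2N_i(s)^{p-2}\le4s^p.$$
So there is $s_i\in[\frac1{32},\frac12]$ with $s_i^2N_i(s_i)^{p-2}=\frac18$. Define
$$T=\operatorname{diag}\Big(\frac\rho{32s_i}\Big),\qquad v(y)=\frac{32}\rho\big(u(Ty)-c\cdot Ty\big).$$
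The diagonal entries of $T$ lie in $[\rho/16,\rho]$. For $y\in B_1$ we have
$$v_i(y)=\frac{u_i(Ty)-c_i}{s_i}\in[-1,1],\qquad\sum_is_i^2\,a_i(c_i+s_iv_i)\,v_{ii}=0.$$

The coefficient $8s_i^2a_i(c_i+s_it)$ has the form required in Definition 1.4, with parameters $(\lambda_is_i,\ \omega_i+\lambda_ic_i)/N_i(s_i)$. So $v$ is a normalized solution in $B_1$, with $\nabla v(0)=0$. Since $s_i\le\frac12$, it follows that
$$\Omega_*(\rho r/16)\le\tfrac12\Omega_*(r).$$
Therefore $\Omega_*(r)\le Cr^\alpha$ with $\alpha=\log2/\log(16/\rho)$.

Now let $u$ be a weak solution. By scaling, assume $R=1$, and take $u^\varepsilon$ from Lemma A.2. If $|\nabla u^\varepsilon|\le M_0$ in $B_{3/4}$, then $u^\varepsilon/M_0$ is a normalized solution there. Apply the bound for $\Omega_*$ in the balls $B_{1/4}(x)$, $x\in B_{1/2}$, and let $\varepsilon\to0$. ∎

### 5.3. Proof of Theorem 1.2

Let $\xi$ be the Lebesgue value of $\nabla u$ at $x_0$, with $\xi_1\ne0$ after relabeling. Take $u^\varepsilon$ from Lemma A.2 on a ball centered at $x_0$.

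By Lemma 2.1 and the $L^2_{\rm loc}$ convergence of the gradients, there is $r>0$ such that $|u_1^\varepsilon|\ge|\xi_1|/2$ in $B_r(x_0)$ for all small $\varepsilon$. After normalization, hypothesis (2) of Theorem 1.5 holds there with $\Lambda$ independent of $\varepsilon$. So the gradients $\nabla u^\varepsilon$ are equicontinuous in $B_{r/2}(x_0)$, and $u\in C^1(B_{r/2}(x_0))$. ∎

## Appendix A. Iteration and approximation

**Lemma A.1** (De Giorgi). *Let $U_r$, $\frac12\le r\le1$, be either the balls $B_r$, or coaxial cylinders in $\mathbb R^3$ of fixed height and radius $rr_0$. Let $\psi$ be bounded and locally Lipschitz in $U_1$. Suppose that for all $t\ge0$ and $\frac12\le r<R\le1$,*
$$\int_{U_r}|\nabla(\psi-t)_+|^2\le\frac\Gamma{(R-r)^2}\,|U_R\cap\{\psi>t\}|.$$
*There is $c>0$, depending only on $U_1$, such that for every $d>0$,*
$$\int_{U_1}\psi_+^2\le c\,d^2(1+\Gamma d^{-2})^{-3/2}\quad\Longrightarrow\quad\psi\le d\ \text{ in }U_{1/2}.$$

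*Proof.* Put
$$r_j=\tfrac12+2^{-j-1},\qquad t_j=d(1-2^{-j}),\qquad X_j=d^{-2}\int_{U_{r_j}}(\psi-t_j)_+^2.$$
Then $\mu_j=|U_{r_j}\cap\{\psi>t_{j+1}\}|\le4^{j+1}X_j$. Hölder's inequality and the embedding $W^{1,2}\subset L^6$ on $U_{r_{j+1}}$ give
$$X_{j+1}\le C\mu_j^{2/3}\big(4^j\Gamma d^{-2}\mu_j+X_j\big)\le C\,64^j(1+\Gamma d^{-2})X_j^{5/3}.$$
Hence $X_j\to0$ if $X_0\le c(1+\Gamma d^{-2})^{-3/2}$. ∎

**Lemma A.2.** *Let $u$ be a weak solution of (1.1) in a neighborhood of $\overline B_1\subset\mathbb R^3$. There are smooth solutions $u^\varepsilon$ in $B_1$ of*
$$\sum_i\big(\varepsilon^2+(u_i^\varepsilon)^2\big)^{(p-2)/2}u^\varepsilon_{ii}=0$$
*such that $\nabla u^\varepsilon\to\nabla u$ in $L^2_{\rm loc}(B_1)$ and*
$$\limsup_{\varepsilon\to0}\ \sup_{B_{3/4}}|\nabla u^\varepsilon|\le C(p)\,\|\nabla u\|_{L^p(B_1)}.$$

*Proof.* For $\varepsilon\ge0$ let $F_\varepsilon(\xi)=\sum_if_\varepsilon(\xi_i)$, where
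$$f_\varepsilon''(t)=(\varepsilon^2+t^2)^{(p-2)/2},\qquad f_\varepsilon(0)=f_\varepsilon'(0)=0.$$
Since $\int_0^\infty(f_0''-f_\varepsilon'')=C\varepsilon^{p-1}$, we have
$$F_0(\xi)-C\varepsilon^{p-1}|\xi|\le F_\varepsilon(\xi)\le F_0(\xi).$$

We use the classical Hilbert–Haar and De Giorgi–Nash theorems (see [Giu03]). They state that a smooth integrand with positive definite Hessian has a minimizer among Lipschitz functions with given smooth boundary values on a ball, and that this minimizer is smooth in the interior. Let $u^\varepsilon$ be the minimizer for $F_\varepsilon$ whose boundary values are those of the mollification of $u$ at scale $\varepsilon$.

Comparison with that mollification gives
$$\limsup_{\varepsilon\to0}\int_{B_1}F_0(\nabla u^\varepsilon)\le\int_{B_1}F_0(\nabla u).$$
By strict convexity, $u$ is the only minimizer of $\int_{B_1}F_0$ with its boundary values. Hence $u^\varepsilon\rightharpoonup u$ in $W^{1,p}(B_1)$.

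For the gradient bound, let $\overline B_R(z)\subset B_1$, and let $x_0$ maximize $(R-|x-z|)^{3/p}|\nabla u^\varepsilon(x)|$ on this ball. Put $r=\frac12(R-|x_0-z|)$ and $M_1=|\nabla u^\varepsilon(x_0)|$, which we may assume positive. Then $|\nabla u^\varepsilon|\le8M_1$ in $B_r(x_0)$.

So $v(y)=u^\varepsilon(x_0+ry)/(8M_1r)$ is a normalized solution with $|\nabla v|\le1$ and $|\nabla v(0)|=\frac18$. Lemma 2.1 with $t_0=0$ and $d=\frac1{32}$ yields
$$\int_{B_1}|\nabla v|^p\ge\int_{B_1}|\nabla v|^2\ge c(p).$$
Therefore
$$R^3\sup_{B_{R/2}(z)}|\nabla u^\varepsilon|^p\le CM_1^pr^3\le C\int_{B_1}|\nabla u^\varepsilon|^p.$$
This proves the stated bound. Lemma 2.1 now bounds $\nabla u^\varepsilon$ in $W^{1,2}_{\rm loc}$, which gives the strong convergence. ∎
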